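\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}
\title{Tight Lower Bounds on the Number of Newton Steps\\ for LP, SDP and Self-Concordant Barriers}
\author{Claude}
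\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Interior point methods solve a linear program with $n$ variables, or a semidefinite program with an $n\times n$ variable, in $O(\sqrt n\log(n/\epsilon))$ Newton steps. Fast solvers, including those for small treewidth, accept this count and make each step cheaper. The known lower bounds on the count restrict where an algorithm may place its iterates.

We prove that the count is optimal up to a constant factor in two oracle models that impose no such restriction. First, let a deterministic algorithm multiply by the constraint matrix $A\in\R^{m\times n}$ and by $A^\top$, and solve systems in $ADA^\top$ for arbitrary positive definite $D$. For $m\le n/2$ and $\epsilon\le n^{-3}$, the query complexity of both LP and SDP is $\Theta(\min\{m,\sqrt n\log(1/\epsilon)\})$. For LPs of treewidth $\tau$ it is $\Theta(\min\{\tau,\sqrt n\log(1/\epsilon)\})$.

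Second, let a randomized algorithm read all derivatives of a $\nu$-self-concordant barrier at polynomially many points per round. Minimizing a linear function then requires $\Omega(\sqrt\nu\log(1/\epsilon))$ rounds. For $\epsilon\le1/\nu$ this matches the bound of Nesterov and Nemirovski.
\end{abstract}

\section{Introduction}

Linear programming (LP) and semidefinite programming (SDP) are usually solved to high accuracy by interior point methods (IPMs). The running time of an IPM is the number of Newton steps times the cost of a step. The bound $O(\sqrt n\log(n/\epsilon))$ on the number of steps is due to Renegar \cite{r88} for LP. Nesterov and Nemirovski \cite{nn94} extended it to SDP and, with $\nu$ in place of $n$, to every convex body with a $\nu$-self-concordant barrier.

We use the following normalized programs, whose analytic centers are known in advance.

\begin{definition}[Linear and semidefinite programming]\label{def:programs}
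Given $A\in\R^{m\times n}$ of rank $m$ with $A\one=0$, and $c\in\R^n$ with $\|c\|_\infty\le1$, the LP is
\begin{align}\label{eq:lp}
\min\{c^\top x: Ax=0,\ \one^\top x=1,\ x\ge0\}.
\end{align}
Given a surjective linear map $\cA:\bS^n\to\R^m$ with $\cA(I)=0$, and $C\in\bS^n$ of spectral norm at most $1$, the SDP is
\begin{align}\label{eq:sdp}
\min\{C\bullet X:\cA(X)=0,\ \tr X=1,\ X\succeq0\}.
\end{align}
\end{definition}

Much of the recent progress on these problems lowers the cost of a step \cite{cls19,dly21,hjstz22}. In particular, Gu and Song \cite{gs22} solve SDPs of small treewidth in time nearly linear in $n$, while still taking about $\sqrt n$ steps. They justify keeping this count \cite[Section 2.2]{gs22} by the fact that every self-concordant barrier for a simplex or a cube has parameter at least the dimension.

That fact limits one method of analysis, and it does not bound the number of steps of any algorithm. Indeed, approximate maximum flow \cite{ckmst11} and high-accuracy problems on $M$-matrices \cite{v25} can be solved with about $n^{1/3}$ linear systems. So the premise of this line of work is itself a question.
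\begin{center}
{\it Does high-accuracy optimization really need $\sqrt n\log(1/\epsilon)$ Newton steps?}
\end{center}
We show that it does in two oracle models.

\subsection{Our Results}

\subsubsection{LP and SDP}

The first model consists of the operations through which a standard IPM uses its constraints.

\begin{definition}[Newton-system oracle]\label{def:oracle}
Let $A\in\R^{m\times n}$ have rank $m$. A query asks for one of
\begin{align*}
Av,\qquad A^\top y,\qquad (ADA^\top)^{-1}r,
\end{align*}
where the algorithm chooses the vectors and the symmetric matrix $D\succ0$. For SDP, $A$ is replaced by $\cA$, and $D$ by any self-adjoint positive definite operator on $\bS^n$.
\end{definition}

The matrix $D$ need not be diagonal, well conditioned, or the Hessian of a barrier. Answers are exact, the objective is known, and computation between queries is free.

\begin{theorem}[Our result on LP and SDP, informal version of Theorem~\ref{thm:lp_sdp}]\label{thm:intro_lp}
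Let $m\le n/2$ and $\epsilon\le n^{-3}$. The deterministic query complexity of estimating the optimal value of \eqref{eq:lp} or of \eqref{eq:sdp} within $\epsilon$ is
\begin{align*}
\Theta\big(\min\{m,\ \sqrt n\log(1/\epsilon)\}\big).
\end{align*}
\end{theorem}

Thus one of two algorithms is always optimal: read the rows of $A$ one at a time, or run the short-step method.

\subsubsection{General Self-Concordant Barriers}

The second model is the setting of \cite{nn94}. It allows randomization and parallel queries.

\begin{definition}[Barrier oracle]\label{def:barrier_oracle}
Let $F$ be a self-concordant barrier for a bounded open convex set $\cK$. On a query $z\notin\cK$ the oracle answers ``outside''. On a query $z\in\cK$ it returns $F(z)$ and all derivatives of $F$ at $z$.
\end{definition}

\begin{theorem}[Our result on barriers, informal version of Theorem~\ref{thm:barrier}]\label{thm:intro_barrier}
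A randomized algorithm that minimizes a linear function to relative accuracy $\epsilon$, given the oracle of a $\nu$-self-concordant barrier and its exact analytic center, needs
\begin{align*}
\Omega\big(\sqrt\nu\log(1/\epsilon)\big)
\end{align*}
rounds of queries. This holds in dimension polynomial in $\nu$ and $\log(1/\epsilon)$, even with polynomially many queries per round.
\end{theorem}

For $\epsilon\le1/\nu$, the short-step method matches this bound using one gradient and one Hessian per round.

\begin{table}[!ht]
\centering\small
\begin{tabular}{|l|l|l|l|}\hline
{\bf Year} & {\bf Reference} & {\bf Algorithms covered} & {\bf Lower bound}\\\hline
1996 & \cite{ty96} & a class of long-step primal-dual methods & $n^{1/3}$\\\hline
2002 & \cite{nt02} & primal-dual steps within Dikin ellipsoids & $\sqrt\nu\log(1/\epsilon)$\\\hline
2008 & \cite{dnt08} & methods that stay near the central path & $\sqrt n/\polylog n$\\\hline
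2026 & Theorem~\ref{thm:intro_lp} & all deterministic, Newton-system oracle & $\min\{m,\sqrt n\log(1/\epsilon)\}$\\\hline
2026 & Theorem~\ref{thm:intro_barrier} & all randomized, barrier oracle & $\sqrt\nu\log(1/\epsilon)$\\\hline
\end{tabular}
\caption{Lower bounds on the number of steps.}
\end{table}

\paragraph{Scope.}
Both theorems bound queries and say nothing unconditional about running time. Theorem~\ref{thm:intro_lp} counts right-hand sides rather than factorizations, and it does not apply to a method that uses the entries of $A$ in other ways, for example to compute exact leverage scores. The barrier in Theorem~\ref{thm:intro_barrier} is constructed for the proof and is not the logarithmic barrier of a polytope. Whether a randomized algorithm can solve every LP to inverse polynomial accuracy with $n^{1/2-\Omega(1)}$ Newton-system queries remains open.

\subsection{Applications}

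\subsubsection{Low-Treewidth Programs}

The dual graph of $A$ has one vertex per row, and two rows are adjacent when some column is nonzero in both. The solvers of \cite{dly21,gs22} use a tree decomposition of this graph to make Newton steps cheap. We determine how far it can reduce their number.

\begin{corollary}\label{cor:treewidth}
Suppose the algorithm is also given a sparsity pattern containing the nonzeros of $A$, and a tree decomposition of the dual graph of that pattern with bags of size at most $\tau\le n/2$. For $\epsilon\le n^{-3}$, the deterministic query complexity of \eqref{eq:lp}, in the worst case over $m$, is $\Theta(\min\{\tau,\sqrt n\log(1/\epsilon)\})$.
\end{corollary}

Here $\tau$ queries suffice to recover all of $A$. The proof is in Section~\ref{sec:first:proof}.

\subsubsection{Methods Whose Iteration Count Depends on the Rank}

Lee and Sidford \cite{ls19} solve LPs with $\widetilde O(\sqrt m\log(1/\epsilon))$ linear systems, using random right-hand sides to estimate leverage scores. For $n=m^2$ and $\epsilon=n^{-3}$, Theorem~\ref{thm:intro_lp} shows that a deterministic algorithm needs $\Omega(m)$ queries. Hence no deterministic algorithm in the model of Definition~\ref{def:oracle} achieves their count.

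\subsection{Related Work}

\paragraph{Lower bounds for path following.}
Todd and Ye \cite{ty96} proved that a class of long-step methods can need $\Omega(n^{1/3})$ iterations to reduce the duality gap by a constant factor. Nesterov and Todd \cite{nt02} showed that the primal-dual central path is nearly a shortest path in the Hessian metric. Deza, Nematollahi and Terlaky \cite{dnt08} built central paths with almost $\sqrt n$ sharp turns. Allamigeon, Benchimol, Gaubert and Joswig \cite{abgj18}, and Allamigeon, Gaubert and Vandame \cite{agv22}, obtained exponential bounds on instances with coefficients of exponential bit length. These arguments are geometric and constrain the trajectory. Ours bound what an algorithm can learn.

\paragraph{Oracle complexity.}
Resisting oracles come from Nemirovski and Yudin \cite{ny83}. The proof of Theorem~\ref{thm:intro_barrier} uses the standard method of hiding a chain of coordinates by a random rotation \cite{ws16,cdhs20}. That method also gives the $(R/r)^{2/3}$ bound for minimization with an oracle for balls of radius $r$ \cite{cjj20}. Diakonikolas and Kornowski \cite{dk26} recently determined, up to a logarithmic factor, the deterministic complexity of packing and covering LPs when only matrix-vector products are allowed.

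\paragraph{Smaller iteration counts.}
Besides \cite{ls19}, Song and Zhang \cite{sz26} give a matrix version of the Lee--Sidford barrier for SDP. Improvements of this kind change the barrier, and those of \cite{ckmst11,v25} use low accuracy or special structure. They are consistent with our bounds.

\section{Technique Overview}

\begin{itemize}
\item Section~\ref{sec:tech:previous} explains why the usual hard instances stop at the exponent $1/3$.
\item Section~\ref{sec:tech:lp} describes the adversary for LP and SDP.
\item Section~\ref{sec:tech:barrier} describes the hard barrier.
\end{itemize}

\subsection{An Overview of Previous Techniques}\label{sec:tech:previous}

A typical oracle lower bound hides coordinates $y_1,\dots,y_T$ and links them by constraints $y_j\ge y_{j-1}-O(1)$. Each query reveals one link. To force the last coordinate away from zero, most coordinates must have size $\Omega(T)$, so $\|y\|_2^2=\Omega(T^3)$. A Euclidean ball hides the unexplored directions, but a barrier with parameter $\nu$ and identity Hessian at the center fits a ball of squared radius only $O(\nu)$. This gives $T=\nu^{1/3}$.

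For LP there is a second difficulty. One linear solve is a global operation, and its condition number is unrestricted. We cannot replace it by a few matrix-vector products.

\subsection{How to Answer a Newton System}\label{sec:tech:lp}

Let $\cL=\ker A$. A solve amounts to a decomposition $v=x+Ds$ with $x\in\cL$ and $s\in\cL^\perp$. We show that for any $D$ and $v$ there is such a pair with $x\perp s$ in which each vector has one large positive and one large negative coordinate. These four \emph{pivots} can be found in any set of a sufficiently large constant size.

Given a nonnegative vector on the other coordinates, we can make it orthogonal to $s$ by putting nonnegative mass on one of the pivots of $s$. The same holds for $x$. So after removing the pivots, the adversary is still free to place a nonnegative vector in either $\cL$ or $\cL^\perp$. By Farkas' lemma, this is the choice the algorithm must discover.

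The price is growth in the norm of that vector. The mass put on a pivot is an inner product with a vector of bounded Euclidean norm, whose average absolute entry is $O(1/\sqrt n)$. A weight function steers later pivots to typical coordinates, and the total weight grows by a factor $1+O(1/\sqrt n)$ per query. This is the rate at which the short-step method makes progress.

\subsection{How to Build a Hard Barrier}\label{sec:tech:barrier}

The Hessian has to be isotropic only in directions that have not been found yet. We therefore penalize each hidden coordinate by a function that is exactly quadratic near zero and grows linearly for large positive values. The chain then costs $O(T^2)$ rather than $T^3$, which gives $T=\sqrt\nu$.

To obtain the logarithm we use $L=\Theta(\log(1/\epsilon))$ chains at geometrically decreasing scales. A chain becomes visible only at objective values that are infeasible until the previous chain is complete. Adding $L$ separate barriers would give parameter $LT^2$ and only the bound $\sqrt{\nu L}$. Instead we place all chains in one concave constraint. Their contributions to its slack form a geometric series, and the parameter stays $O(T^2)$.

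\paragraph{Roadmap.}
Section~\ref{sec:preli} collects notation and known facts. Section~\ref{sec:framework} gives the adversary for an unknown subspace. Section~\ref{sec:first} derives the results on LP, SDP and treewidth. Section~\ref{sec:second} proves the result on barriers and depends only on Section~\ref{sec:preli}.

\section{Preliminaries}\label{sec:preli}

\subsection{Basic Notions}

We write $\|\cdot\|$ for the Euclidean norm, $e_i$ for a standard basis vector, $\one$ for the all-ones vector and $\bS^n$ for the symmetric $n\times n$ matrices. Logarithms are natural unless a base is shown. For index sets $S'\subseteq S$, we embed $\R^{S'}$ in $\R^S$ by padding with zeros.

\begin{definition}[Projection query]
Let $\cL\subseteq\R^S$ be a subspace. A projection query is a pair $(D,v)$ with $D\succ0$ and $v\in\R^S$. Its answer is the pair $x\in\cL$, $s\in\cL^\perp$ with $x+Ds=v$.
\end{definition}

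The answer exists and is unique: $x+Ds=0$ implies $s^\top Ds=0$, and the dimensions of $\cL$ and $\cL^\perp$ add up to $|S|$.

\subsection{Self-Concordance}

Let $f$ be a smooth convex function on an open convex set that tends to $+\infty$ at the boundary. We call $f$ \emph{self-concordant with constant $C$} if $|f'''|\le2C(f'')^{3/2}$ along every line. It is a \emph{$\nu$-self-concordant barrier} if this holds with $C=1$ and also $(f')^2\le\nu f''$ along every line. Its minimizer is the \emph{analytic center}. We write $\|u\|_z^2=\nabla^2f(z)[u,u]$.

\begin{lemma}[{\cite[Chapter 5]{n18}}]\label{lem:sc_lower}
If $f$ is self-concordant with constant $C$, then for all $z,z'$ in its domain,
\begin{align*}
f(z')\ge f(z)+\langle\nabla f(z),z'-z\rangle+\frac{\|z'-z\|_z^2}{2(1+C\|z'-z\|_z)}.
\end{align*}
\end{lemma}

This is the usual lower bound combined with $r-\log(1+r)\ge r^2/(2+2r)$.

\begin{lemma}[Short-step method, \cite{r88,nn94}]\label{lem:short_step}
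Let $F$ be a $\nu$-self-concordant barrier for a bounded set $\cK$, and let $0<\epsilon\le1/2$. Starting from the analytic center, $O(\sqrt\nu\log(\nu/\epsilon))$ Newton steps produce $z\in\cK$ with
\begin{align}\label{eq:accuracy}
c^\top z-\inf_{u\in\cK}c^\top u\le\epsilon\Big(\sup_{u\in\cK}c^\top u-\inf_{u\in\cK}c^\top u\Big).
\end{align}
\end{lemma}

\subsection{Random Directions}

\begin{lemma}[Concentration on the sphere, see \cite{b97}]\label{lem:sphere}
If $v$ is uniform on the unit sphere of a $d$-dimensional subspace and $\|u\|\le\rho$, then $\Pr[|\langle v,u\rangle|\ge1]\le2\exp(-d/(2\rho^2))$.
\end{lemma}

\section{General Adversary Framework}\label{sec:framework}

Section~\ref{sec:framework:main} states a lower bound for deciding the Farkas alternative. Section~\ref{sec:framework:answer} answers one query, Section~\ref{sec:framework:ext} removes the pivots, and Section~\ref{sec:framework:proof} iterates the two steps.

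\subsection{Main Statement}\label{sec:framework:main}

\begin{theorem}[Farkas alternative]\label{thm:farkas}
Let $n\ge10^6$, $T\le n/16$ and $4T<m<n-4T$. Let $K\ge n\exp(384T/\sqrt n)$. For every deterministic algorithm that makes at most $T$ Newton-system queries, there are matrices $A^+,A^-\in\R^{m\times n}$ with orthonormal rows on which it receives the same answers, such that:
\begin{itemize}
\item some $p\in\ker A^+$ has $p\ge0$, $p_1=1$ and $\|p\|_1\le K$;
\item some $q\in\range((A^-)^\top)$ has $q\ge0$, $q_1=1$ and $\|q\|_1\le K$.
\end{itemize}
\end{theorem}

\subsection{Answering One Query}\label{sec:framework:answer}

\begin{lemma}[Four pivots]\label{lem:pivots}
Let $(D,v)$ be a projection query on $\R^S$ with $v\ne0$, and let $S_0\subseteq S$ have at least $2\cdot10^5$ elements. There are distinct $i,i',j,j'\in S_0$ and nonzero $x,s\in\R^S$ such that $x+Ds=v$, $\langle x,s\rangle=0$, and
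\begin{align}\label{eq:pivots}
\min\{x_i,-x_{i'}\}\ge\frac{\|x\|}{24},\qquad \min\{s_j,-s_{j'}\}\ge\frac{\|s\|}{24}.
\end{align}
\end{lemma}

\begin{proof}
For $d>0$ let $N=D(D+dI)^{-1}$, so that $0\prec N\prec I$. As $d$ runs from $0$ to $\infty$, $N$ moves continuously from $I$ to $0$. Fix $d$ such that the average of $N_{kk}$ over $k\in S_0$ is $1/2$. Then at least a third of the indices in $S_0$ have $N_{kk}\ge1/4$, and at least a third have $N_{kk}\le3/4$. Put $u=(I-N)v\neq0$. By scaling $v$ we may assume $\|u\|=1$.

The vector $u$ and each row of $N$ have norm at most $1$, so each has at most $10^4$ entries of absolute value above $0.01$. Since $|S_0|/3>4\cdot10^4+3$, we can greedily choose distinct $i,i',j,j'\in S_0$ with
\begin{align*}
N_{ii},N_{i'i'}\ge\tfrac14,\qquad N_{jj},N_{j'j'}\le\tfrac34,\qquad |u_k|\le0.01,\qquad |N_{kl}|\le0.01
\end{align*}
for all distinct $k,l$ among the four. Let $z=e_i-e_{i'}-e_j+e_{j'}$, and for $\lambda>0$ set
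\begin{align*}
x=u+\lambda Nz,\qquad s=d^{-1}\big(u-\lambda(I-N)z\big).
\end{align*}
We have $d^{-1}D(I-N)=N$ and $(I+d^{-1}D)u=v$. Hence $x+Ds=v$ for every $\lambda$. Moreover,
\begin{align*}
d\langle x,s\rangle=1+\lambda\langle u,(2N-I)z\rangle-\lambda^2z^\top N(I-N)z.
\end{align*}
Since $\|z\|=2$, we have $0<z^\top N(I-N)z\le1$ and $|\langle u,(2N-I)z\rangle|\le2$. So this quadratic has a positive root, which we take as $\lambda$. It satisfies $1\le2\lambda+\lambda^2$, and therefore $\lambda\ge0.4$.

Each of $x_i$, $-x_{i'}$, $ds_j$ and $-ds_{j'}$ is at least $\lambda(0.25-0.03)-0.01\ge0.195\lambda$. Both $\|x\|$ and $d\|s\|$ are at most $1+2\lambda\le4.5\lambda$. As $0.195/4.5>1/24$, this proves \eqref{eq:pivots}.
\end{proof}

\subsection{Removing the Pivots}\label{sec:framework:ext}

Fix the output of Lemma~\ref{lem:pivots}, and let $S'=S\setminus\{i,i',j,j'\}$. For a subspace $\cM\subseteq\R^{S'}$ define
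\begin{align*}
\Ext(\cM)=\R x+\{p\in\R^S: p_{S'}\in\cM,\ p_i=p_{i'}=0,\ \langle s,p\rangle=0\}.
\end{align*}
Below, $\cM^\perp$ is the complement within $\R^{S'}$.

\begin{lemma}[Extension]\label{lem:ext}
The following statements hold for every $\cM$.
\begin{enumerate}[label=(\roman*)]
\item We have
\begin{align*}
\Ext(\cM)^\perp=\R s+\{q\in\R^S: q_{S'}\in\cM^\perp,\ q_j=q_{j'}=0,\ \langle x,q\rangle=0\},
\end{align*}
a space of dimension $\dim\cM^\perp+2$. In particular, $(x,s)$ is the answer to $(D,v)$ for $\Ext(\cM)$.
\item Any projection query to $\Ext(\cM)$ can be answered using one projection query to $\cM$, by a procedure that does not otherwise depend on $\cM$.
\item Every nonnegative $p'\in\cM$ extends to a nonnegative vector in $\Ext(\cM)$ whose pivot entries sum to at most $24|\langle s,p'\rangle|/\|s\|$. Every nonnegative $q'\in\cM^\perp$ extends to a nonnegative vector in $\Ext(\cM)^\perp$ whose pivot entries sum to at most $24|\langle x,q'\rangle|/\|x\|$.
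\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $p$ and $q$ from the two sets in braces. Then $\langle p,q\rangle=\langle p_{S'},q_{S'}\rangle=0$, and also $\langle x,q\rangle=\langle s,p\rangle=\langle x,s\rangle=0$. So the two spaces are orthogonal. Since $x_i\ne0$ and $s_j\ne0$, their dimensions are $\dim\cM+2$ and $\dim\cM^\perp+2$, which add up to $|S|$.

(ii) Define linear maps $E,G:\R^{S'}\to\R^S$ by
\begin{align*}
Ep'=p'-\frac{\langle s,p'\rangle}{s_j}e_j,\qquad Gq'=q'-\frac{\langle x,q'\rangle}{x_i}e_i.
\end{align*}
Then $G^\top E=I$. Let $\cL_0=\Ext(\{0\})$, and let the two columns of $Z$ be a basis of $\Ext(\R^{S'})^\perp$. By the definition of $\Ext$ and by (i),
\begin{align*}
\Ext(\cM)=\cL_0\oplus E\cM,\qquad \Ext(\cM)^\perp=\range(Z)\oplus G\cM^\perp.
\end{align*}
In particular, $Z^\top E=0$, and the columns of $[Z\ G]$ are a basis of $\cL_0^\perp$.

Given a query $(D',v')$, put $B=Z(Z^\top D'Z)^{-1}Z^\top$ and
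\begin{align*}
\widehat D=G^\top(D'-D'BD')G,\qquad \widehat v=G^\top(I-D'B)v'.
\end{align*}
The matrix $\widehat D$ is a Schur complement of $[Z\ G]^\top D'[Z\ G]$, so it is positive definite. Let $(\widehat x,\widehat s)$ be the answer to $(\widehat D,\widehat v)$ for $\cM$, and set
\begin{align*}
s'=G\widehat s+B(v'-D'G\widehat s),\qquad x'=v'-D's'.
\end{align*}
Then $s'\in\Ext(\cM)^\perp$, $Z^\top x'=0$, and $G^\top x'=\widehat v-\widehat D\widehat s=\widehat x$. Thus $x'-E\widehat x$ is orthogonal to the columns of $[Z\ G]$ and lies in $\cL_0$. Hence $x'\in\Ext(\cM)$, and $(x',s')$ is the required answer.

(iii) Let $\gamma=\langle s,p'\rangle$. If $\gamma\ge0$, add $(\gamma/|s_{j'}|)e_{j'}$ to $p'$. Otherwise add $(|\gamma|/s_j)e_j$. The result is nonnegative and orthogonal to $s$, and \eqref{eq:pivots} bounds the new entry. For $q'$, use $x,i,i'$ in place of $s,j,j'$.
\end{proof}

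\subsection{Proof of Theorem~\ref{thm:farkas}}\label{sec:framework:proof}

\begin{proof}
\textbf{Invariants.} The adversary performs at most $2T$ \emph{steps}. After $t$ steps it holds a set $S_t\subseteq[n]$ of size $n-4t$ containing $1$, a weight vector $w\in\R^{S_t}_{>0}$, and a map $\cL_t$ from subspaces of $\R^{S_t}$ to subspaces of $\R^n$. This map is a composition of $t$ extension maps. Initially $S_0=[n]$, $w=\one$, and the map is the identity. With $W=\|w\|_1$, the invariants are:
\begin{enumerate}[label=(\alph*)]
\item $W\le n(1+192/\sqrt n)^t$.
\item For every $\cM$ and every nonnegative $p'\in\cM$, some nonnegative $p\in\cL_t(\cM)$ has $p_1=p'_1$ and $\|p\|_1\le\langle w,p'\rangle$. The same holds for $\cM^\perp$ and $\cL_t(\cM)^\perp$.
\end{enumerate}

\textbf{One step.} Consider a projection query on $\R^{S_t}$ with a nonzero vector. We have $|S_t|\ge n-8T\ge n/2$, and fewer than $n/4$ indices have $w_k>4W/n$. So the set
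\begin{align*}
\{k\in S_t\setminus\{1\}:w_k\le4W/n\}
\end{align*}
has at least $n/4-1\ge2\cdot10^5$ elements. Apply Lemma~\ref{lem:pivots} with pivots from this set. Delete the pivots to obtain $S_{t+1}$, put $\cL_{t+1}=\cL_t\circ\Ext$, and for $k\in S_{t+1}$ update
\begin{align*}
w_k\gets w_k+\frac{96W}{n}\left(\frac{|x_k|}{\|x\|}+\frac{|s_k|}{\|s\|}\right).
\end{align*}
Each pivot had weight at most $4W/n$, so Lemma~\ref{lem:ext}(iii) preserves (b). A unit vector has $\ell_1$ norm at most $\sqrt n$, which preserves (a).

\textbf{Projection queries on $\R^n$.} Applying Lemma~\ref{lem:ext}(ii) $t$ times reduces such a query to one on $\R^{S_t}$. If the reduced vector is zero, its answer is $(0,0)$ for all subspaces. Otherwise the adversary takes one step and uses Lemma~\ref{lem:ext}(i). In both cases it obtains an answer that is correct for every subspace $\cL_t(\cM)$, where $t$ is the updated count. Later steps only shrink this family of subspaces, so the answer remains correct.

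Let $\cZ_t=\cL_t(\R^{S_t})^\perp$. These spaces increase with $t$, and $\dim\cZ_t=2t$. Since $\Ext$ preserves inclusion, $\cZ_t\subseteq\cL_t(\cM)^\perp$ for all $\cM$. The second component of every answer given so far lies in $\cZ_t$.

\textbf{Newton-system queries.} The adversary also keeps a subspace $Y\subseteq\R^m$ and a bijective linear isometry $U:Y\to\cZ_t$. After each step it enlarges $Y$ by two dimensions and extends $U$. This is possible because $2t\le4T<m$, and the enlarged $Y$ can be chosen to contain any one prescribed vector. The final matrix $A$ will have a kernel of the form $\cL_t(\cM)$, and $A^\top$ will be an isometry extending $U$. The following answers are correct for every such $A$.
\begin{itemize}
\item For $Av$, answer the projection query $(I,v)$ by $(x,s)$, and return $U^{-1}s$.
\item For $A^\top y$, take one step with an arbitrary nonzero query, include $y$ in $Y$, and return $Uy$.
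\item For $(ADA^\top)^{-1}r$, obtain $v=A^\top r$ as above. Answer $(D,v)$ by $(x,s)$, and return $y=U^{-1}s$. Indeed, $r=Av=ADs=ADA^\top y$.
\end{itemize}
Each query uses at most two steps.

\textbf{Completion.} When the algorithm stops, $t\le2T$, so $m-2t\ge1$ and $n-m-2t\ge1$. Choose subspaces $\cM^+,\cM^-\subseteq\R^{S_t}$ of codimension $m-2t$ with $e_1\in\cM^+$ and $e_1\perp\cM^-$. Both spaces $\cL_t(\cM^\pm)^\perp$ have dimension $m$. Extend $U$ to isometries $(A^\pm)^\top$ from $\R^m$ onto them. The two matrices agree with all answers. Invariant (b), applied to $e_1$, gives $p$ and $q$, and (a) bounds their $\ell_1$ norms by $W\le n\exp(384T/\sqrt n)\le K$.
\end{proof}

\section{Our First Result: LP and SDP}\label{sec:first}

We state the result in Section~\ref{sec:first:main}, reduce the Farkas alternative to LP and SDP in Section~\ref{sec:first:reduction}, and choose the parameters in Section~\ref{sec:first:proof}.

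\subsection{Main Statement}\label{sec:first:main}

\begin{theorem}[Formal version of Theorem~\ref{thm:intro_lp}]\label{thm:lp_sdp}
Let $n>10^6$, $1\le m\le n/2$ and $0<\epsilon\le n^{-3}$. A deterministic algorithm that estimates the value of every instance of \eqref{eq:lp} within additive error $\epsilon$ makes more than
\begin{align*}
\min\left\{\frac m{10},\ \frac{\sqrt n\log(1/\epsilon)}{4000}\right\}
\end{align*}
Newton-system queries in the worst case. The same holds for \eqref{eq:sdp}. For both problems, $O(\min\{m,\sqrt n\log(1/\epsilon)\})$ queries suffice.
\end{theorem}

\subsection{Reducing the Farkas Alternative to LP and SDP}\label{sec:first:reduction}

\begin{lemma}\label{lem:to_lp}
Let $A^\pm\in\R^{m\times(n-1)}$ have rank $m$ and admit vectors $p,q$ as in Theorem~\ref{thm:farkas}, with $K\ge1$. Put $J=[I\ \ {-\one}]\in\R^{(n-1)\times n}$ and $c=e_n-e_1/K$. The value of \eqref{eq:lp} is at most $-K^{-2}$ for $A=A^+J$, and at least $0$ for $A=A^-J$. Moreover, a query to a matrix $A'J$ can be answered by one query to $A'$.
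\end{lemma}

\begin{proof}
The matrix $J$ has full row rank and $J\one=0$, so both instances are valid. For $A^+J$, the point $(p,0)/\|p\|_1$ is feasible and has value at most $-K^{-2}$. If $x\ge0$ and $A^-Jx=0$, then
\begin{align*}
0=\langle q,Jx\rangle\ge x_1-Kx_n=-Kc^\top x.
\end{align*}
The last claim is clear for products. For solves, $(A'J)D(A'J)^\top=A'(JDJ^\top)A'^\top$ and $JDJ^\top\succ0$.
\end{proof}

\begin{lemma}\label{lem:to_sdp}
Given an instance of \eqref{eq:lp}, let $\cA(X)=A\diag(X)$, and let $C$ be the diagonal matrix with diagonal $c$. Then \eqref{eq:sdp} has the same value, and a query to $\cA$ can be answered by one query to $A$.
\end{lemma}

\begin{proof}
The diagonals of feasible matrices are exactly the feasible vectors. Products are immediate. For an operator $\cD\succ0$ on $\bS^n$, we have $\cA\cD\cA^*=ADA^\top$, where $D_{kl}=(e_ke_k^\top)\bullet\cD(e_le_l^\top)$ defines a positive definite matrix.
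\end{proof}

\subsection{Proof of Theorem~\ref{thm:lp_sdp}}\label{sec:first:proof}

\begin{proof}
\textbf{Lower bound.} Let $T$ be the integer part of the stated minimum, and let $K=n\epsilon^{-1/10}$. Then $T\le(n-1)/16$, $4T<m<n-1-4T$, and
\begin{align*}
(n-1)\exp\big(384T/\sqrt{n-1}\big)\le n\exp\big(400T/\sqrt n\big)\le K.
\end{align*}
Run an algorithm with at most $T$ queries on the objective of Lemma~\ref{lem:to_lp}, and apply Theorem~\ref{thm:farkas} in dimension $n-1$. The algorithm returns the same estimate on two instances whose values differ by at least
\begin{align*}
K^{-2}=n^{-2}\epsilon^{1/5}\ge\epsilon^{13/15}>2\epsilon.
\end{align*}
It therefore fails on one of them. Lemma~\ref{lem:to_sdp} transfers the bound to SDP.

\textbf{Upper bound.} The $m$ queries $A^\top e_i$ reveal the instance. Alternatively, apply Lemma~\ref{lem:short_step} to $-\sum_i\log x_i$ or $-\log\det X$. The parameter is $n$, and the analytic center is $\one/n$ or $I/n$. Each Newton system is a system in $ADA^\top$ bordered by one row and column for the normalization constraint. Block elimination solves it with $O(1)$ queries. Finally, $\log(n/\epsilon)=O(\log(1/\epsilon))$.
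\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:to_lp} applies unchanged to $\min\{c^\top x:Ax=0,\ 0\le x\le\one\}$, whose feasible set contains the center of the box. So the lower bound also holds for the box-constrained programs of \cite{dly21,gs22}, with inner radius $1/2$ and diameter at most $\sqrt n$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:treewidth}]
For the lower bound, take $m=\tau$, the full pattern, and a single bag. For the upper bound, a graph with a tree decomposition of bag size $\tau$ has a proper coloring with $\tau$ colors. If $y$ is the indicator of a color class, each column of the pattern meets at most one row of the class, so $A^\top y$ reveals all those rows. Thus $\tau$ queries reveal $A$. The short-step method gives the other term.
\end{proof}

\section{Our Second Result: Self-Concordant Barriers}\label{sec:second}

Section~\ref{sec:second:main} states the result. Section~\ref{sec:second:chain} constructs one chain, and Section~\ref{sec:second:body} combines $L$ chains into a convex body. Section~\ref{sec:second:barrier} verifies the barrier, and Section~\ref{sec:second:proof} proves the lower bound.

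\subsection{Main Statement}\label{sec:second:main}

\begin{theorem}[Formal version of Theorem~\ref{thm:intro_barrier}]\label{thm:barrier}
There are absolute constants $c_0,\nu_0>0$ with the following property. Let $\nu\ge\nu_0$, $0<\epsilon\le1/1600$, $Q\ge1$ and $0<\delta<1$. There is a distribution over bounded open convex sets $\cK$, each with a $C^\infty$ $\nu$-self-concordant barrier, in dimension
\begin{align*}
O\big(\nu^2\log(1/\epsilon)\cdot\log(Q\nu\log(1/\epsilon)/\delta)\big).
\end{align*}
All instances have the same analytic center and the same objective $c$. Every randomized algorithm that uses at most $c_0\sqrt\nu\log(1/\epsilon)$ rounds, with at most $Q$ barrier queries per round, outputs a point of $\cK$ satisfying \eqref{eq:accuracy} with probability at most $\delta$.
\end{theorem}

Throughout this section, $T\ge2$, $L\ge1$ and $M>T$ are integers. The symbols $C_1,\dots,C_4\ge1$ and all implied constants are absolute.

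\subsection{One Chain}\label{sec:second:chain}

We need two fixed functions of one variable. Let $h$ be the convolution of $\max\{u-2,0\}$ with a smooth even probability density supported on $[-1,1]$. Then $h$ is smooth, convex and nondecreasing, and
\begin{align*}
h(u)=0\ \ (u\le1),\qquad h(u)=u-2\ \ (u\ge3),\qquad h(u)\ge\max\{u-2,0\}.
\end{align*}
Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and to $0$ outside $[-3/2,3/2]$. Define $\psi$ on $(-2,\infty)$ by
\begin{align*}
\psi(0)=\psi'(0)=0,\qquad \psi''(u)=\kappa(u)+(1-\kappa(u))\frac{2}{(u+2)^2}.
\end{align*}
Then $\psi(u)=u^2/2$ on $[-1,1]$, and $\psi(u)\ge\max\{0,|u|-1/2\}$ by convexity. Also $\psi(u)=O(u)$ for $u\ge0$, and $\psi(u)\to\infty$ as $u\to-2$.

\begin{definition}[Chain function]\label{def:chain}
Let $v_1,\dots,v_T\in\R^M$ be orthonormal. For $(b,y)\in\R\times\R^M$, write $y_0=b-T$ and $y_j=\langle v_j,y\rangle$ for $j\in[T]$. Define
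\begin{align}\label{eq:chain}
f(b,y)=\frac{b^2+\|y\|^2}{2}+\sum_{j=1}^T\left[\psi(y_j)-\frac{y_j^2}{2}-\log\left(1-\frac{h(y_{j-1})}{y_j+5}\right)\right]
\end{align}
on the open convex set where $y_j>-2$ and $y_j+5>h(y_{j-1})$ for all $j\in[T]$. A bracket whose two conditions do not both hold is $+\infty$.
\end{definition}

\begin{lemma}\label{lem:chain}
The function $f$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $f\ge0$, $f(0,0)=0$, and $\|y\|\le f(b,y)+T$.
\item $f$ is self-concordant with constant $C_1$, and $\nabla^2f\succ0$.
\item $\min_yf(b,y)\le C_2T^2$ for $0\le b\le40T$.
\item If $b\ge14T$ and $f(b,y)<\infty$, then $y_T>1$.
\item If $y_{j-1}<1$ and $|y_j|<1$, the $j$-th bracket in \eqref{eq:chain} vanishes in a neighborhood of $(b,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $y_\perp$ be the component of $y$ orthogonal to all $v_j$. Then $f$ is the sum of $b^2/2$, $\|y_\perp\|^2/2$, the values $\psi(y_j)$, and the logarithmic terms. All are nonnegative and vanish at the origin. Also $\|y\|\le\|y_\perp\|+\sum_{j\ge1}|y_j|\le f+(T+1)/2$.

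(ii) At a boundary point one of these nonnegative terms tends to infinity. Put $\rho(u)=\psi(u)+\log(u+5)$ and $g_j=y_j+5-h(y_{j-1})$, so that
\begin{align*}
f=\frac{b^2+\|y_\perp\|^2}{2}+\sum_{j=1}^T\big(\rho(y_j)-\log g_j\big).
\end{align*}
For $u>-2$ we have $(u+5)^{-2}\le\min\{1/9,(u+2)^{-2}\}$. Since $(u+2)^{-2}\le4$ on the support of $\kappa$,
\begin{align*}
\rho''(u)\ge\frac89\kappa(u)+\frac{1-\kappa(u)}{(u+2)^2}\ge\frac1{5(u+2)^2},\qquad |\rho'''(u)|=O\big((u+2)^{-3}\big).
\end{align*}
Restrict to a line with velocity $(\dot b,\dot y)$. Each $g_j$ is concave, so $H_j:=(g_j'/g_j)^2-g_j''/g_j$ is a sum of two nonnegative terms, and
\begin{align}\label{eq:chain_hessian}
f''\ge\dot b^2+\|\dot y_\perp\|^2+\sum_{j=1}^T\left(\frac{\dot y_j^2}{5(y_j+2)^2}+H_j\right).
\end{align}
Direct differentiation gives
\begin{align*}
|(\log g_j)'''|\le5H_j^{3/2}+\frac{|h'''(y_{j-1})|\,|\dot y_{j-1}|^3}{g_j}.
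\end{align*}
The last term vanishes unless $y_{j-1}\in[1,3]$. In that case $g_j\ge2$, and $\dot y_{j-1}^2$ is at most $125$ times the term of \eqref{eq:chain_hessian} belonging to $y_{j-1}$. For $j=1$ that term is $\dot b^2$. Hence $|f'''|$ is at most a constant times the sum of the $3/2$ powers of the terms in \eqref{eq:chain_hessian}. This is $O((f'')^{3/2})$.

(iii) Take $y=40T\sum_jv_j$. Then $g_j\ge7$, each of $\psi(y_j)$ and the logarithmic terms is $O(T)$, and $b^2=O(T^2)$.

(iv) In the domain, $y_j>h(y_{j-1})-5\ge y_{j-1}-7$. So $y_T>13T-7T>1$.

(v) This follows from $\psi(u)=u^2/2$ on $[-1,1]$ and $h=0$ on $(-\infty,1]$.
\end{proof}

\subsection{Combining the Chains}\label{sec:second:body}

Let $f_1,\dots,f_L$ be chain functions, each with its own orthonormal vectors. The variables are $t\in\R$ and $x=(x_1,\dots,x_L)\in(\R^M)^L$, and the objective is $t$. For $k\in[L]$ and $\lambda>0$ put
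\begin{align*}
\sigma_k=20^{-k},\qquad \lambda_k(t)=\sqrt{t+\sigma_k^2},\qquad \Phi_k(\lambda,x_k)=\lambda f_k\left(\frac{20T\sigma_k}{\lambda},\frac{x_k}{\lambda}\right).
\end{align*}
The perspective function $\Phi_k$ is jointly convex. It is nonincreasing in $\lambda$ because $f_k(0)=0$. Where it is finite it is strictly decreasing in $\lambda$, since $f_k$ is strictly convex and its argument is nonzero.

For $\lambda\ge\sigma_k/2$ let $m_k(\lambda)=\min_{x_k}\Phi_k(\lambda,x_k)$. By Lemma~\ref{lem:chain}, the minimum is attained and
\begin{align}\label{eq:mk}
0\le m_k(\lambda)\le C_2T^2\lambda.
\end{align}
The function $m_k$ is convex. By rotational symmetry it does not depend on the orthonormal vectors. Define
\begin{align*}
\phi_k(t,x)=\Phi_k(\lambda_k(t),x_k),\qquad s(t,x)=\sum_{k=1}^L\big(m_k(\sigma_k)-\phi_k(t,x)\big),
\end{align*}
and
\begin{align*}
\cK=\{(t,x):0<t<4,\ s(t,x)>0\},\qquad \theta=3C_2T^2.
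\end{align*}

\begin{lemma}\label{lem:body}
The set $\cK$ is bounded, open and convex, and the range of $t$ on $\cK$ is $(0,4)$. At every point of $\cK$ and for every $k$,
\begin{align}\label{eq:body}
s\le\theta\lambda_k(t),\qquad \phi_k\le2\theta\lambda_k(t),\qquad \|x_k\|\le3\theta\lambda_k(t).
\end{align}
\end{lemma}

\begin{proof}
Since $\lambda_k$ is concave and $\Phi_k$ is convex and nonincreasing in $\lambda$, each $\phi_k$ is convex. It is continuous on its open domain. So $\cK$ is convex and open. If each $x_k$ minimizes $\Phi_k(\sigma_k,\cdot)$, strict monotonicity gives $s(t,x)>0$ for every $t>0$. This proves the claim about the range.

By \eqref{eq:mk}, the secant of $m_k$ between $\sigma_k/2$ and $\sigma_k$ has slope at least $-C_2T^2$. We also have $\lambda_k(t)-\sigma_k\le t/\sigma_k$. Convexity and \eqref{eq:mk} therefore give
\begin{align*}
m_k(\sigma_k)-m_k(\lambda_k(t))\le C_2T^2\min\{\sigma_k,\ t/\sigma_k\}.
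\end{align*}
The minima form two geometric series with ratio $1/20$ and terms at most $\sqrt t$, so they sum to at most $3\sqrt t$. Consequently
\begin{align*}
s+\sum_{k=1}^L\big(\phi_k-m_k(\lambda_k(t))\big)\le\theta\sqrt t.
\end{align*}
On $\cK$ all terms on the left are nonnegative. Together with $\sqrt t\le\lambda_k(t)$ and \eqref{eq:mk}, this proves the first two bounds in \eqref{eq:body}. Lemma~\ref{lem:chain}(i) then gives $\|x_k\|/\lambda_k(t)\le2\theta+T\le3\theta$, so $\cK$ is bounded.
\end{proof}

\subsection{The Barrier}\label{sec:second:barrier}

In this section primes denote derivatives along a line with velocity $(\dot t,\dot x)$, and $a=|\dot t|/t$.

\begin{lemma}\label{lem:compatible}
On $\cK$ we have $|\phi_k'''|\le6\big(a+C_1\sqrt{\phi_k''/\lambda_k}\big)\phi_k''$.
\end{lemma}

\begin{proof}
We drop the index $k$. From $\lambda=(t+\sigma^2)^{1/2}$ we get
\begin{align}\label{eq:lambda}
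|\lambda'|\le a\lambda,\qquad 0\le-\lambda''\le a^2\lambda,\qquad |\lambda'''|\le2a|\lambda''|.
\end{align}
Let $z=(20T\sigma,x)/\lambda$, so that $\phi=\lambda f(z)$. Put
\begin{align*}
\mu=\langle\nabla f(z),z\rangle-f(z),\qquad H=\nabla^2f(z)[z',z'].
\end{align*}
Lemma~\ref{lem:sc_lower}, applied to $z$ and the origin, gives $\|z\|_z^2\le2\mu(1+C_1\|z\|_z)$. Hence $\mu\ge0$ and
\begin{align}\label{eq:znorm}
\|z\|_z\le2C_1\mu+\sqrt{2\mu}.
\end{align}
Since $\lambda z$ is affine along the line, $\lambda z''=-2\lambda'z'-\lambda''z$. Also $\mu'=\nabla^2f(z)[z,z']$. Using these identities,
\begin{align*}
\phi''&=-\lambda''\mu+\lambda H,\\
\phi'''&=-\lambda'''\mu-3\lambda''\nabla^2f(z)[z,z']-3\lambda'H+\lambda\nabla^3f(z)[z',z',z'].
\end{align*}
Write $P=-\lambda''\mu\ge0$ and $R=\lambda H\ge0$, so that $\phi''=P+R$. The first, third and fourth terms of $\phi'''$ are at most $2aP$, $3aR$ and $2C_1R\sqrt H$ in absolute value. By Cauchy--Schwarz, \eqref{eq:znorm} and \eqref{eq:lambda}, the second is at most
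\begin{align*}
3|\lambda''|\big(2C_1\mu+\sqrt{2\mu}\big)\sqrt H=6C_1P\sqrt H+3\sqrt{2PR}\sqrt{|\lambda''|/\lambda}\le6C_1P\sqrt H+3a(P+R).
\end{align*}
Adding the four bounds and using $H\le\phi''/\lambda$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $G=-\theta\log s-\log t-\log(4-t)$. For a suitable $C_3$, the function $F=C_3^2G$ is a $C_4T^2$-self-concordant barrier for $\cK$. Its analytic center does not depend on the orthonormal vectors.
\end{lemma}

\begin{proof}
\textbf{Boundary.} By \eqref{eq:body}, the values of the $f_k$ are bounded on $\cK$. So at a boundary point with $0<t<4$, all $\phi_k$ are finite and continuous, and $s=0$. Thus $G$ tends to infinity at every boundary point.

\textbf{Derivatives.} With $\bar a=|\dot t|/(4-t)$,
\begin{align*}
G''=\theta\left(\frac{s'}s\right)^2+\theta\,\frac{-s''}{s}+a^2+\bar a^2,
\end{align*}
and all four terms are nonnegative. Cauchy--Schwarz gives $(G')^2\le(\theta+2)G''$. The first bound of \eqref{eq:body} gives
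\begin{align*}
\frac{\phi_k''}{\lambda_k}\le\theta\,\frac{-s''}{s}\le G''\qquad\text{for every }k.
\end{align*}
Summing Lemma~\ref{lem:compatible} over $k$ yields $|s'''|\le6(1+C_1)\sqrt{G''}\,(-s'')$. Since $\theta\ge1$,
\begin{align*}
|G'''|\le\theta\frac{|s'''|}{s}+3\theta\frac{|s'||s''|}{s^2}+2\theta\left|\frac{s'}s\right|^3+2a^3+2\bar a^3\le(6C_1+11)(G'')^{3/2}.
\end{align*}
Take $C_3=3C_1+6$. Then $F$ is self-concordant with constant $1$, and its parameter is $C_3^2(\theta+2)\le C_4T^2$. This bound is independent of $L$ and $M$.

\textbf{Center.} Let $1\le t<4$. Then $20T\sigma_k/\lambda_k(t)<T$, so $y_0<0$ in every chain. By Lemma~\ref{lem:chain}(v), all brackets vanish near $x=0$. Hence $x_k=0$ minimizes $\Phi_k(\lambda_k(t),\cdot)$. It follows that $(t,0)\in\cK$ and $\nabla_xG(t,0)=0$.

The function $s(t,0)$ is increasing in $t$ and independent of the orthonormal vectors. So $\partial_tG(2,0)\le0$, and the strictly convex function $G(\cdot,0)$ has a critical point $t_c\in[2,4)$ that is also independent of them. The analytic center is $(t_c,0)$.
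\end{proof}

\subsection{Proof of Theorem~\ref{thm:barrier}}\label{sec:second:proof}

List the $N=TL$ vectors of all chains as $v_1,\dots,v_N$, chain by chain. For a point $(t,x)$ with $t>0$ and an index $i$ in chain $k$, put $\xi_i=\langle v_i,x_k\rangle/\lambda_k(t)$.

Call $(t,x)$ \emph{admissible} if $0<t<4$ and $\|x_k\|\le3\theta\lambda_k(t)$ for all $k$. Call it \emph{$\ell$-uninformed} if it is not admissible, or if $|\xi_i|<1$ for all $i\ge\ell$.

\begin{lemma}[One vector per round]\label{lem:local}
For each $\ell\in[N]$ there is a function $O_\ell$ of the query and of $v_1,\dots,v_\ell$ alone that equals the oracle's answer at every $\ell$-uninformed query. Moreover, an $\ell$-uninformed point of $\cK$ has $t>\sigma_k^2$, where $k$ is the chain containing $\ell$.
\end{lemma}

\begin{proof}
An inadmissible point is outside $\cK$ by Lemma~\ref{lem:body}. Consider an admissible $\ell$-uninformed point.

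If $t\le\sigma_k^2$, the first argument of $f_k$ is at least $20T/\sqrt2>14T$. The last coordinate of chain $k$ is smaller than $1$, so the point is outside $\cK$ by Lemma~\ref{lem:chain}(iv). This proves the second claim.

If $t>\sigma_k^2$, the first argument of $f_{k'}$ is smaller than $20T\sigma_{k'}/\sigma_k\le T$ for every $k'>k$. So $y_0<0$ in all later chains. For each $i>\ell$ we have $|\xi_i|<1$, and the preceding coordinate is either $\xi_{i-1}<1$ or one of these values $y_0$. By Lemma~\ref{lem:chain}(v), the bracket with index $i$ vanishes near the query. The remaining brackets involve only $v_1,\dots,v_\ell$.

Accordingly, let $O_\ell$ answer ``outside'' if the query is inadmissible or has $t\le\sigma_k^2$. Otherwise let it evaluate the formulas for $\cK$ and $F$ with all brackets of index above $\ell$ deleted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Take $\nu_0=4C_4$ and
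\begin{align*}
T=\big\lfloor\sqrt{\nu/C_4}\big\rfloor,\qquad L=\Big\lfloor\log_{400}\frac1{4\epsilon}\Big\rfloor,\qquad M=T+\Big\lceil18\theta^2\log\frac{2QN^2}{\delta}\Big\rceil.
\end{align*}
Choose the orthonormal vectors of the chains independently and uniformly at random. By Lemma~\ref{lem:barrier}, $F$ is a $\nu$-self-concordant barrier with a fixed analytic center. The dimension $1+LM$ is as claimed. For a suitable $c_0$ we have $N-1\ge c_0\sqrt\nu\log(1/\epsilon)$.

It suffices to consider a deterministic algorithm with $N-1$ rounds, since we can condition on its random choices and pad with unused rounds. We regard its output as a query in round $N$.

Consider the simulated run in which round $\ell$ is answered by $O_\ell$. In this run, the queries of round $\ell$ depend only on $v_1,\dots,v_{\ell-1}$. Fix $i\ge\ell$. Conditioned on $v_1,\dots,v_{i-1}$, those queries are fixed, and $v_i$ is uniform on the unit sphere of a subspace of dimension at least $M-T$. By Lemma~\ref{lem:sphere}, a given query is admissible and has $|\xi_i|\ge1$ with probability at most
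\begin{align*}
2\exp\left(-\frac{M-T}{18\theta^2}\right)\le\frac{\delta}{QN^2}.
\end{align*}
By a union bound, with probability at least $1-\delta$ every query of every round $\ell$ is $\ell$-uninformed.

On this event, Lemma~\ref{lem:local} and induction on $\ell$ show that the simulated run is the real run. Its output is then $N$-uninformed. So it is either outside $\cK$ or has
\begin{align*}
t>\sigma_L^2=400^{-L}\ge4\epsilon.
\end{align*}
The objective ranges over $(0,4)$, so in the latter case \eqref{eq:accuracy} fails.
\end{proof}

\end{document}
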